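# The conductor–discriminant inequality and hypergeometric motives at wild primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the conductor of a smooth projective hypersurface or hyperelliptic curve divides the discriminant of any integral equation, with no restriction on dimension, degree or residue characteristic. For plane curves this answers a question of Sutherland. We also prove, in every rank, the conjecture of Roberts and Rodriguez Villegas on conductors of hypergeometric motives at wild primes. Both results rest on a new principle: cohomology classes that extend to a $p$-adic tubular neighbourhood are fixed by a corresponding upper ramification group.

## 1. Introduction

Let $K/\mathbb Q_p$ be finite, with ring of integers $\mathcal O$, uniformizer $\pi$ and valuation $v(\pi)=1$. Fix a prime $\ell\ne p$. The conductor exponent of an $\ell$-adic Galois representation $V$ is $a(V)=\operatorname{codim}V^I+\operatorname{Sw}(V)$, where $I$ is inertia. Cohomology is geometric unless stated otherwise.

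The modular method for generalized Fermat equations depends on controlling conductors. Cazorla García and Villagra Torcomian [CV] compute them at odd places for a family of Frey hyperelliptic curves, and deduce wild conductors of certain rank two hypergeometric motives. Their method needs explicit roots and $p\neq2$. We address two general problems behind such computations.

### 1.1. Conductor and discriminant

The inequality $a\le v(\text{discriminant})$ is known for:

- elliptic curves (Ogg, Saito) and curves of genus two [Li];
- hyperelliptic curves when $p\ne2$ [OS];
- cyclic covers of the line of degree prime to $p$, with a suitable discriminant (Kohls; [OSS]).

For smooth plane curves it is a question of Sutherland, recorded in [BKSW, §5.2]. It is known for Picard curves when $p\ge5$ [BKSW] and for some other classes of quartics [BCLS], [BS, Prop. 5.2].

**Theorem A.** *Let $f:\mathcal X\to\mathbb A^N_{\mathcal O}$ be projective, with $\mathcal X$ smooth over $\mathcal O$. Let $\Delta\in\mathcal O[T_1,\dots,T_N]$ be nonzero modulo $\pi$, and suppose $f$ is smooth over $\{\Delta\neq0\}$. Fix $i$. Suppose that, for each irreducible component $Z$ of $\{\Delta=0\}_{\bar K}$, the local monodromy of $R^if_*\mathbb Q_\ell$ around $Z$ has fixed space of codimension at most $\operatorname{ord}_Z\Delta$. Then, for every $x\in\mathcal O^N$ with $\Delta(x)\ne0$,*
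$$a\big(H^i(X_x,\mathbb Q_\ell)\big)\le v(\Delta(x)).$$

**Corollary.** *The following hold for every $p$.*

1. *If $X\subset\mathbb P^{d+1}_K$ is a smooth hypersurface with integral equation $F=0$, then $a(H^d(X))\le v(\operatorname{disc}F)$.*
2. *If $X:y^2+Q(x)y=P(x)$ is a hyperelliptic curve of genus $g$, with $P,Q$ integral of degrees at most $2g+2$ and $g+1$, then $a(H^1(X))\le v\big(2^{-4g-4}\operatorname{disc}_{2g+2}(4P+Q^2)\big)$.*

Several of the earlier results also bound the number of components of a regular model. We bound only the conductor exponent.

### 1.2. Hypergeometric motives

We follow [RRV]. Let $\gamma=(\gamma_1,\dots,\gamma_{\kappa+3})$, $\kappa\geq0$, be nonzero integers with sum $0$ and gcd $1$. Write, in lowest terms,
$$\frac{\prod_{\gamma_j<0}(T^{-\gamma_j}-1)}{\prod_{\gamma_j>0}(T^{\gamma_j}-1)}=\frac{q_\infty(T)}{q_0(T)},\qquad n=\deg q_0=\deg q_\infty\ge1.\tag{1}$$
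Put $M=\prod\gamma_j^{\gamma_j}$ and
$$X_u=\Big\{y\in\mathbb P^{\kappa+2}:\ \text{all } y_j\ne0,\ \ \sum y_j=0,\ \ \prod y_j^{\gamma_j}=u\Big\}.$$
For $t\in K\setminus\{0,1\}$, let $H_t$ be the weight $\kappa$ quotient of the primitive part of $H^\kappa_c(X_{Mt},\mathbb Q_\ell)$. Up to Tate twist, it is the $\ell$-adic realization of the hypergeometric motive $H(\gamma,t)$.

For a root of unity $\lambda$ whose order has $p$-part $p^j$, put $w(\lambda)=(j+\frac1{p-1})v(p)$ if $j>0$, and $w(\lambda)=0$ if $j=0$. Let $s_0$ and $s_\infty$ be the sums of $w(\lambda)$ over the roots of $q_0$ and $q_\infty$, with multiplicity. Define the *ramp*
$$R(k)=\max(s_0,\,s_\infty-k)+\min(0,k).$$

Let $K=\mathbb Q_p$, $k=v(t)$ and $v(t-1)\le0$. Roberts and Rodriguez Villegas conjecture [RRV, §13] that
$$a(H_t)\le\sigma(k)-\deg F_p,\quad\text{with equality if }p\nmid k.$$
Here $\sigma(k)=n+R(k)$, and $F_p$ is the Euler factor, of degree $\dim H_t^I$. Equivalently, $\operatorname{Sw}(H_t)\le R(k)$, with equality if $p\nmid k$. They note that the equality is known for trinomials, the case $\kappa=0$, by [LNV].

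**Theorem B.** *The conjecture is true. More precisely, let $K/\mathbb Q_p$ be any finite extension, $t\in K\setminus\{0,1\}$ and $k=v(t)$.*

1. *Suppose $p\nmid k$. Put $m=k+s_0-s_\infty$, a nonzero integer. Let $q=q_0$ if $m>0$ and $q=q_\infty$ if $m<0$. Then $\operatorname{Sw}(H_t)=R(k)$ and, counting roots without multiplicity,*
$$a(H_t)=n+R(k)-\#\{\lambda:\ q(\lambda)=0,\ \lambda^m=1\}.$$
2. *Suppose $p\mid k$. Then the ramification breaks $b_1,\dots,b_n$ of $H_t$ satisfy*
$$\sum_i\min(pb_i,\,b_i+1)\le R(k)+\max(0,v(t-1)).$$
*In particular, if $v(t-1)\le 0$, then $\operatorname{Sw}(H_t)\le R(k)$, strictly unless $R(k)=0$.*

For example, take the Dwork quintic $\gamma=(-5,1,1,1,1,1)$ over $\mathbb Q_5$, with $5\nmid k$. The conductor exponent is $9$ for $k<0$, is $9-k$ for $1\le k\le4$, and is $3$ for $k>5$.

As in the conjecture, $q_0$ and $q_\infty$ have rational coefficients. We do not treat general cyclotomic parameters.

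### 1.3. The main tool

Conductors and breaks do not change if we replace $K$ by a complete extension with the same uniformizer and perfect residue field. So **from now on the residue field $\mathbb F$ is algebraically closed and uncountable.**

Let $G=\operatorname{Gal}(\bar K/K)$, with upper ramification groups $G^x$. Put $G[r]=G$ for $0<r<1$ and $G[r]=G^{(r-1)+}$ for $r\ge1$. Then
$$a(V)=\int_0^\infty\operatorname{codim}V^{G[r]}\,dr,\qquad \#\{i:b_i>x\}=\operatorname{codim}V^{G[x+1]}.\tag{2}$$

Let $\mathcal Z$ be a closed subscheme, with ideal $J$, of a smooth quasi-projective $\mathcal O$-scheme $\mathcal P$. For rational $r>0$, the *tube* $T_r(\mathcal Z)$ is the open subspace of the generic fibre of the formal completion of $\mathcal P$ on which all local sections of $J$ have valuation $>r$.

**Theorem C.** *Suppose $\mathcal Z$ is projective over $\mathcal O$ with smooth generic fibre $Z$. There is an integer $d\geq1$ such that, for all $r$, $i$ and $\Lambda=\mathbb Z/\ell^\nu$, the group $G[r]$ acts trivially on*
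$$d\cdot\operatorname{im}\big(H^i(T_r(\mathcal Z),\Lambda)\to H^i(Z,\Lambda)\big).$$

Measuring ramification by connected components of tubes is the idea of Abbes and Saito [AS]. Theorem C is a version for higher cohomology. In §3 we count the classes that extend to a tube by an Euler characteristic.

## 2. Tubes

We use Berkovich's comparison theorem [Be2, Cor. 3.5]. Let $\mathcal T$ be an $\mathcal O$-scheme of finite type, $S$ a subscheme of its special fibre, and $\mathcal G$ a constructible $\Lambda$-sheaf on its generic fibre. Then, Galois-equivariantly,
$$R\Gamma(\operatorname{sp}^{-1}S,\mathcal G)=R\Gamma(S,R\Psi\mathcal G).\tag{3}$$

**Lemma 1.** *Let $E\in\mathcal O[S]$ be Eisenstein of degree $e$, and let $W_r=\{v(E(S))>r\}$. If $0<r<1$, then $W_r=\{v(S)>r/e\}$. If $r\ge1$, then $W_r$ is a finite disjoint union of discs $\{v(S/\varpi-1)>\rho\}$, with $E(\varpi)=0$ and $\rho\ge0$, and each disc is stable under $G[r]$.*

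*Proof.* If $\varpi$ is a root nearest to $S$, then
$$v(E(S))=\sum_{E(\varpi')=0}\min\big(v(S-\varpi),v(\varpi-\varpi')\big).$$
This gives the shape of $W_r$.

Suppose $K(\varpi)/K$ is Galois, with Herbrand function $\varphi$. For $v(S-\varpi)=(i+1)/e$, the sum equals $\varphi(i)+1$ [Se, IV §3, Lemma 3]. So $\sigma\varpi$ lies in the disc of $\varpi$ for all $\sigma\in G[r]$.

In general, write $\varpi=h(\varpi_1)$, where $h\in\mathcal O[S]$ and $\varpi_1$ is a uniformizer of the Galois closure, with minimal polynomial $E_1$. Since $E_1$ divides $E\circ h$, the map $h$ sends the disc for $E_1$ containing $\varpi_1$ and $\sigma\varpi_1$ into a single disc of $W_r$. ∎

### Proof of Theorem C

**Step 1.** Suppose $\mathcal Z$ is strictly semistable over $\mathcal O_L$ for some finite $L/K$, and that $\mathcal P$ has relative dimension at least $\dim\mathcal Z$. We show that $G[r]$ acts trivially on all of $H^*(T_r(\mathcal Z),\Lambda)$.

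Write $r=a/b$ with $a,b$ positive integers, and let $\mathcal T=\operatorname{Spec}_{\mathcal P}\mathcal O_{\mathcal P}[J^b/\pi^a]$. The ideal $(J,J^b/\pi^a)$ defines a copy of $\mathcal Z$ in $\mathcal T$. The points specializing to its special fibre $\mathcal Z_s$ form exactly $T_r(\mathcal Z)$. By (3),
$$R\Gamma(T_r(\mathcal Z),\Lambda)=R\Gamma(\mathcal Z_s,\Psi),\qquad \Psi:=(R\Psi_{\mathcal T}\Lambda)|_{\mathcal Z_s}.$$

Let $y\in\mathcal Z_s$ be a closed point, and let $E$ be the minimal polynomial of a uniformizer of $L$. By semistability,
$$\hat{\mathcal O}_{\mathcal Z,y}\cong\mathcal O[[x_1,\dots,x_h]]/(E(x_1\cdots x_c)).$$
Two presentations of a complete local $\mathcal O$-algebra by the same power series ring differ by an automorphism. So we may take $\hat{\mathcal O}_{\mathcal P,y}=\mathcal O[[x,z]]$, with $J=(E(x_1\cdots x_c),z_1,z_2,\dots)$. By (3), $\Psi_y=R\Gamma(\Omega,\Lambda)$, where
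$$\Omega=\{v(x_i)>0,\ \ v(z_j)>r,\ \ x_1\cdots x_c\in W_r\}.$$

Suppose $r<1$. Then $\Omega$ is stable under scaling by the closed unit disc, which contracts it to the origin. Cohomology with coefficients prime to $p$ is invariant under products with a disc, so $\Omega$ is acyclic. Hence $\Psi=\Lambda$, and $G$ acts trivially on $H^*(\mathcal Z_s,\Lambda)$.

Suppose $r\ge1$. Then $\Omega$ has one piece for each disc of $W_r$. On the piece with centre $\varpi$, the function $\epsilon=x_1\cdots x_c/\varpi$ satisfies $v(\epsilon-1)>0$. Replacing $x_1$ by $x_1/\epsilon$ identifies the piece with the product of an open polydisc and
$$\{x_1\cdots x_c=\varpi,\ v(x_i)>0\}.$$
This is a semistable Milnor fibre, whose cohomology ring is generated by the Kummer classes of $x_1,\dots,x_c$.

Thus $H^*(\Omega,\Lambda)$ is generated by these classes, which are defined over $K$, and by the idempotents of the pieces, which $G[r]$ fixes by Lemma 1. So $G[r]$ acts trivially on the cohomology sheaves of $\Psi$. It therefore acts on $H^*(\mathcal Z_s,\Psi)$ through an $\ell$-group. Being pro-$p$, it acts trivially.

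**Step 2.** In general, apply de Jong's theorem [dJ, Thm. 6.5] to the closure of each component of $Z$. This gives a projective $\mathcal Y\to\mathcal Z$ such that $Y=\mathcal Y_K\to Z$ is surjective and generically finite, and each component of $\mathcal Y$ is strictly semistable over some $\mathcal O_L$. The kernel of $H^i(Z,\Lambda)\to H^i(Y,\Lambda)$ is killed by the product $d$ of the generic degrees.

Embed $\mathcal Y$ in $\mathbb P^N\times\mathcal P$ over $\mathcal P$, with $N$ large. The projection maps $T_r(\mathcal Y)$ into $T_r(\mathcal Z)$. So $H^i(T_r(\mathcal Z))\to H^i(Y)$ factors through $H^i(T_r(\mathcal Y))$, on which $G[r]$ acts trivially by Step 1. Hence $d(\sigma-1)$ kills the image in $H^i(Z,\Lambda)$ for all $\sigma\in G[r]$. ∎

We shall use Theorem C in the following form.

**Proposition 2.** *Let $B\subset\mathbb A^N_{\mathcal O}$ be open and $f:\mathcal X\to B$ projective, with $\mathcal X$ smooth over $\mathcal O$. Suppose $f$ is smooth over an open set $U\subset B_K$. Let $\mathcal V$ be a lisse subquotient of $R^if_*\mathbb Q_\ell|_U$, with $\mathbb Z_\ell$-lattice $\mathcal F$. Let $x\in B(\mathcal O)\cap U(K)$, and let $B_r$ be the polydisc $\{v(T_j-x_j)\ge r\}$, with $r>0$ rational. Let $S_\nu\subset\mathcal F_x/\ell^\nu$ be the image of $H^0(B_r\cap U,\mathcal F/\ell^\nu)$. Then*
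$$\dim\mathcal V_x^{G[r]}\ge\limsup_\nu\ \tfrac1\nu\operatorname{length}S_\nu .$$

*Proof.* We claim that there is $d\geq1$ such that $G[r]$ acts trivially on $dS_\nu$ for all $\nu$. This suffices. Indeed, $\mathcal V_x^{G[r]}$ is the common kernel of finitely many operators $d(\sigma-1)$, and their common kernel on $\mathcal F_x/\ell^\nu$ has length $\nu\dim\mathcal V_x^{G[r]}+O(1)$.

The claim does not depend on the lattice, and it passes to lisse subsheaves. It also passes to their quotients, because the geometric monodromy is semisimple, so that sections lift after multiplication by a fixed integer. We may therefore take $\mathcal V=R^if_*\mathbb Q_\ell|_U$.

Work over $\bar K$, with $j:U\to B$ the inclusion. By the decomposition theorem [BBD, 6.2.5], a shift of the intermediate extension of $\mathcal V$ is a summand of $Rf_*\mathbb Q_\ell$. Its lowest cohomology sheaf is $j_*\mathcal V$. We obtain a map $j_*\mathcal V[-i]\to Rf_*\mathbb Q_\ell$ inducing the identity on $\mathcal V$. Clearing denominators and reducing gives maps
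$$\big((j_*\mathcal F)/\ell^\nu\big)[-i]\longrightarrow Rf_*\mathbb Z/\ell^\nu .$$

The cokernel of $(j_*\mathcal F)/\ell^\nu\to j_*(\mathcal F/\ell^\nu)$ embeds in the torsion of $R^1j_*\mathcal F$, so its exponent is bounded independently of $\nu$. Also, $j_*$ commutes with analytification [Be1, §7.5]. Taking cohomology on $B_r$, we see that a fixed multiple of every element of $S_\nu$ is the restriction of a class in $H^i(f^{-1}B_r,\mathbb Z/\ell^\nu)$. Since $f^{-1}B_r$ contains the tube $T_r(f^{-1}x)$, Theorem C proves the claim. ∎

## 3. Euler characteristics of discs

Let $\mathcal V$ be a lisse $\mathbb Q_\ell$-sheaf of rank $n$ on $\mathbb A^1_{\bar K}\setminus\Sigma$, with $\Sigma$ finite and with quasi-unipotent local monodromy. Let $\mathcal F$ be a lattice and $j$ the inclusion into $\mathbb A^1$. Let $a_s$ be the codimension of the local monodromy invariants at $s$. For $c\in\bar K$ and $r\in\mathbb Q$, put
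$$D(c,r)=\{v(T-c)\ge r\},\qquad\chi(c,r)=\chi\big(D(c,r),(j_*\mathcal F)/\ell\big).$$

The next proposition is essentially due to Huber [Hu] and Ramero [Ra]; see also [Ba]. We prove the form we need, using the local computations familiar from Henrio's Hurwitz trees.

**Proposition 3.** *There is a function $\delta(c,r)$, depending only on the disc $D(c,r)$, which is continuous and piecewise affine in $r$ with finitely many pieces, and has the following properties.*

(a) *With $\delta'$ the left derivative in $r$,*
$$\chi(c,r)=n-\sum_{s\in\Sigma\cap D(c,r)}a_s+\delta'(c,r).$$

(b) *For $r\gg0$ (resp. $r\ll0$), $\delta(c,r)=\sum w(\lambda)$, summed over the eigenvalues of the local monodromy at $c$ (resp. $\infty$). If $\mathcal F$ is unramified at the Gauss point of $D(c,r)$, then $\delta(c,r)=0$.*

(c) *The function $\chi(c,r)$ is nondecreasing in $r$, and $\operatorname{length}H^0(D(c,r)\setminus\Sigma,\mathcal F/\ell^\nu)\ge\nu\chi(c,r)$.*

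*Proof.* Let $h:Y\to\mathbb P^1$ be the Galois cover cut out by $\mathcal F/\ell$, with group $\Gamma$. Let $\theta$ be the Brauer character of $\mathcal F/\ell$. Mark the points above $\Sigma\cup\{c,\infty\}$, and choose a $\Gamma$-equivariant semistable model of the marked curve with smooth components. After refinement, the points above any given Gauss point correspond to components.

A *vertex* $y$ is a component $C_y$, with its valuation $v_y$. Let $C_y^\circ$ be $C_y$ minus its nodes and marked points. An *edge* is the formal fibre of a node, or the punctured formal fibre of a marked point.

An element $g\ne1$ of $\Gamma$ fixes no unmarked point of $Y$. So it cannot exchange the ends of an annulus: for a coordinate $z$, the function $gz-z$ would have two slopes, hence a zero.

*Definition of $\delta$.* For $g\ne1$ fixing $y$, put $i_y(g)=\min\{v_y(gF-F):v_y(F)\ge0\}$. This is positive only if $g$ acts trivially on $C_y$, in which case $g$ has $p$-power order. For $y$ above the Gauss point of $D(c,r)$, define
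$$\delta(c,r)=\sum_{g}i_y(g)\,(n-\theta(g)),$$
summed over the nontrivial $p$-elements fixing $y$.

Let $e$ be a $g$-stable edge at $y$, with a coordinate $z$ that reduces to a uniformizer on $C_y$. The function $gz/z-1$ has no zero on $e$, so its valuation is affine in $v(z)$. We claim that
$$v(gz/z-1)=i_y(g)+n_{y,e}(g)\,v(z),\qquad\operatorname{Tr}\big(g\mid R\Gamma_c(C_y^\circ,\mathbb Q_\ell)\big)=\sum_{ge=e}n_{y,e}(g),\tag{4}$$
where the first formula defines the integer $n_{y,e}(g)$. There are two cases.

- Suppose $g$ acts nontrivially on $C_y$. Then $i_y(g)=0$, and $n_{y,e}(g)+1$ is the multiplicity of the corresponding fixed point of $C_y$. There is no fixed point in $C_y^\circ$, since it would lift to $Y$ by Weierstrass preparation. So (4) is the Lefschetz formula.
- Suppose $g$ acts trivially on $C_y$. Dividing $g-1$ by a constant of valuation $i_y(g)$ and reducing gives a nonzero rational vector field on $C_y$. By Weierstrass preparation it has no zero or pole on $C_y^\circ$. It has order $n_{y,e}(g)+1$ at the point given by $e$. Its divisor has degree $\chi(C_y)$, which gives (4).

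The first formula in (4) shows that $\delta$ is continuous and piecewise affine. The two ends of an annulus have opposite values of $n_{y,e}(g)$. On a punctured disc, $n_{y,e}(g)=0$ and $i_y(g)=v(\zeta-1)$, where $g$ acts on the tangent line by $\zeta$.

*Proof of (b).* The second assertion is clear. The first follows from the last remark and the identity
$$\sum_{1\ne\zeta\in\mu_{p^N}}v(\zeta-1)(1-\xi(\zeta))=\Big(j+\frac1{p-1}\Big)v(p),$$
for a character $\xi$ of order $p^j>1$. The relation $\prod_{\zeta^p=\zeta'}(1-\zeta)=1-\zeta'$ reduces this identity to $N=j$. In that case $\sum v(\zeta-1)=jv(p)$ and $\sum v(\zeta-1)\xi(\zeta)=-v(p)/(p-1)$.

*Proof of (a).* Put $D=D(c,r)$, and write $j_!$ also for extension by zero across $h^{-1}\Sigma$. We may add $c$ to $\Sigma$. The complex $R\Gamma(h^{-1}D,j_!\mathbb Z_\ell)$ is perfect over $\mathbb Z_\ell[\Gamma]$. Let $\operatorname{Tr}(g)$ be its character. By Brauer theory [Il1],
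$$\chi(D,j_!\mathcal F/\ell)=\frac1{|\Gamma|}\sum_{g\ \ell\text{-regular}}\operatorname{Tr}(g)\theta(g).$$

Compute $\operatorname{Tr}(g)$ using (3). Nodes and marked points contribute $0$, and each $g$-fixed vertex above $D$ contributes the trace in (4). For $g\ne1$ the interior edges cancel, leaving the sum of $n_{y,e}(g)$ over the $g$-stable edges that leave $h^{-1}D$.

The edges leaving $h^{-1}D$ form one $\Gamma$-orbit. Fix one, $e$, with stabilizer $\Gamma_e$. Then
$$\chi(D,j_!\mathcal F/\ell)-n\,(1-\#(\Sigma\cap D))=-\frac1{|\Gamma_e|}\sum_{g}n_{y,e}(g)(n-\theta(g)),$$
summed over the nontrivial $p$-elements of $\Gamma_e$; the other elements have $n_{y,e}(g)=0$. Above the Gauss point of $D(c,r')$, with $r'$ slightly less than $r$, we have $v(z)=(r-r')/|\Gamma_e|$. So the right side is $\delta'(c,r)$. Adding the stalks at $\Sigma\cap D$ gives (a).

*Proof of (c).* The sheaf $\mathcal G=(j_*\mathcal F)/\ell$ has no punctual sections. Hence $R\Psi\mathcal G[1]$ is perverse on the reduction $\mathbb A^1_{\mathbb F}$ of $D$ [Il2, §4]. By Artin vanishing, $H^i(D,\mathcal G)=0$ for $i\ge2$. The sheaf $(j_*\mathcal F)/\ell^\nu$ is an iterated extension of $\nu$ copies of $\mathcal G$, and the bound on the length follows.

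Let $D^\circ=\{v(T-c)>r\}$. The vertex computation above shows that $\chi(D^\circ,\mathcal G)=\chi(c,r+\varepsilon)$ for small $\varepsilon>0$. By (3),
$$\chi(D,\mathcal G)-\chi(D^\circ,\mathcal G)=\chi_c(\mathbb G_{m,\mathbb F},R\Psi\mathcal G).$$
This is at most $0$, because perverse sheaves on $\mathbb G_m$ have nonnegative Euler characteristic by the Grothendieck–Ogg–Shafarevich formula. ∎

For $c\notin\Sigma$, parts (a) and (b) give a Jensen formula:
$$\int_{r_0}^\infty(n-\chi(c,r))\,dr=\delta(c,r_0)+\sum_{s\in\Sigma}a_s\max(0,v(s-c)-r_0).\tag{5}$$
Since $D(c,r)\setminus\Sigma$ is connected, the sections counted in (c) inject into the stalk at $c$.

## 4. Proof of Theorem A

Let $U=\{\Delta\ne0\}_K$, and let $\mathcal F$ be a lattice in $\mathcal V=R^if_*\mathbb Q_\ell|_U$, which has rank $n$. We restrict to a line through $x$, chosen so that sections on a disc in the line extend to the polydisc of the same radius.

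Let $A_\nu$ be the coordinate ring of the normalization of $\mathbb A^N_{\bar K}$ in the finite étale $U_{\bar K}$-scheme representing $\mathcal F/\ell^\nu$. Each $\xi\in\mathcal F_x/\ell^\nu$ defines a Taylor expansion $A_\nu\to\bar K[[T_1-x_1,\dots,T_N-x_N]]$. Expanding a finite set of generators, for all $\nu$ and $\xi$, gives countably many power series.

Since $\mathbb F$ is uncountable, we can choose $g\in\mathcal O^N$, with sufficiently general reduction, so that:

1. for every homogeneous component $h$ of these series, $v(h(g))$ is the Gauss valuation of $h$;
2. the polynomial $\Delta(x+Tg)\in\mathcal O[T]$ is nonzero modulo $\pi$;
3. the line $x+Tg$ meets the reduced divisor $\{\Delta=0\}_{\bar K}$ transversally at smooth points.

Suppose $\xi$ extends to a section over the part of the disc $\{x+Tg:v(T)\ge r\}$ lying in $U$. The generators of $A_\nu$ pull back to analytic functions there. These are integral over $\bar K[T]$, hence bounded, hence analytic on the whole disc. By condition 1, their Taylor series converge on $B_r$. So $\xi$ extends to $B_r\cap U$.

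Apply §3 to the restriction of $\mathcal V$ to the line. Propositions 2 and 3(c) give
$$\operatorname{codim}\mathcal V_x^{G[r]}\le n-\chi(0,r)\qquad(r>0).$$
By condition 2 and smooth proper base change, $\mathcal F$ is unramified at the Gauss point of $D(0,0)$. So $\delta(0,0)=0$. By condition 3 and the hypothesis, $a_s\le\operatorname{ord}_{T=s}\Delta(x+Tg)$. Now (2) and (5) give
$$a(\mathcal V_x)\le\sum_s\operatorname{ord}_{T=s}\Delta(x+Tg)\cdot\max(0,v(s))=v(\Delta(x)).$$
The last equality is read from the Newton polygon of the primitive polynomial $\Delta(x+Tg)$. ∎

*Proof of the Corollary.* Take the universal family over the affine space of coefficients. On each standard chart the equation can be solved for one coefficient, so the total space is smooth over $\mathcal O$. In both cases the discriminant is a primitive integer polynomial whose nonvanishing is equivalent to smoothness. In characteristic $0$ the general singular member has a single ordinary double point. By Picard–Lefschetz, the fixed space of the local monodromy has codimension at most $1$. So Theorem A applies. ∎

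## 5. The hypergeometric family

### 5.1. A compactification with smooth total space

Let $\mathbf P=\{\sum y_j=0\}\cong\mathbb P^{\kappa+1}_{\mathbb Z}$. The hyperplanes $y_j=0$ form a relative simple normal crossings (snc) divisor, with complement $\Pi$. Let $\phi=\prod y_j^{\gamma_j}:\Pi\to\mathbb G_m$, so that $X_u=\phi^{-1}(u)$.

The bundle $\mathcal E=\Omega^1_{\mathbf P}(\log)$ is the quotient of the trivial bundle $\{\sum c_j\,d\log y_j:\sum c_j=0\}$ by the line spanned by $c=y$. Since $\gamma$ is primitive, *the zero scheme of $\omega=d\log\phi$ is the section $[\gamma]\in\mathbf P(\mathbb Z)$.*

Fix $m\in\mathbb Z$. On $\mathbf P\times\mathbb A^1_\tau$, add $\{\tau=0\}$ to the boundary and consider the monomial $\eta=\phi\tau^{-m}$. After finitely many blow-ups of intersections of boundary components, $\eta$ becomes a morphism to $\mathbb P^1$. These blow-ups preserve smoothness, the relative snc property and the bundle of logarithmic differentials.

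Let $\mathcal X=\eta^{-1}(\mathbb G_m)$, with boundary $\partial$ and projection $\operatorname{pr}:\mathcal X\to\mathbf P$. The map
$$f=(\tau,\eta):\mathcal X\to B=\mathbb A^1\times\mathbb G_m$$
is projective, and
$$\Omega^1_{\mathcal X}(\log\partial)=\operatorname{pr}^*\mathcal E\oplus\mathcal O_{\mathcal X}\,d\log\tau,\qquad d\log\eta=\operatorname{pr}^*\omega-m\,d\log\tau.\tag{6}$$

After inverting $\prod\gamma_j$, the section $[\gamma]$ lies in $\Pi$ and $\phi(\gamma)=M$. By (6), $f$ is then smooth, with relative snc boundary, over
$$U=\{\tau\ne0,\ \eta\tau^m\ne M\}.$$
There it compactifies the family $X_{\eta\tau^m}$. In particular, over $\mathbb Z[1/(\ell\prod\gamma_j)]$, the sheaves $R^i\phi_!\mathbb Q_\ell$ and $R^i\phi_*\mathbb Q_\ell$ are lisse on $\mathbb G_m\setminus\{M\}$ and commute with base change.

### 5.2. Monodromy

Let $F$ be a prime field of characteristic different from $\ell$. Restrict to a dense open subset of $\mathbb G_{m,F}$ over which $\phi$ is smooth and these sheaves are lisse and commute with base change. Let $\mathcal H_F$ be the image of $R^\kappa\phi_!\mathbb Q_\ell\to R^\kappa\phi_*\mathbb Q_\ell$, taken modulo constants if $\kappa=0$.

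We deduce its monodromy from Katz's theory. For related realization results, see [AG].

**Lemma 4.** (a) *In positive characteristic, the tame part of the local monodromy of $\mathcal H_F$ at $0$ has exactly one Jordan block for each distinct root of $q_0$ of order prime to the characteristic. The same holds at $\infty$ with $q_\infty$.*

(b) *The sheaf $\mathcal H_{\mathbb Q}$ on $\mathbb G_m\setminus\{M\}$ is geometrically irreducible, with stalk $H_t$ at $Mt$. Its local monodromies at $0$ and $\infty$ have characteristic polynomials $q_0$ and $q_\infty$, and $a_M=1$.*

(c) *Over $\mathbb Q$, the other geometric constituents of $R^\kappa\phi_!\bar{\mathbb Q}_\ell$ are Kummer sheaves. The nontrivial ones correspond, with multiplicity, to the roots $\lambda\ne1$ cancelled in (1). For $i\ne\kappa$, the sheaf $R^i\phi_!\mathbb Q_\ell$ is geometrically constant.*

*Proof.* First let $F$ be finite, and use $\bar{\mathbb Q}_\ell$-coefficients. Let $\mathcal L_\psi$ be an Artin–Schreier sheaf. Let $\mathcal K$ be the multiplicative $!$-convolution of the perverse sheaves $[\gamma_j]_*\mathcal L_\psi[1]$, where $[\gamma_j]$ is the power map.

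Pushforward by Frobenius preserves $\mathcal L_\psi$, so we may replace each $\gamma_j$ by its part prime to the characteristic. By Kummer induction and cancellation [Ka, 8.9.1, 8.4.7], $\mathcal K$ is perverse, and its geometric constituents are:

- one Kummer sheaf for each cancelled root of order prime to the characteristic;
- a multiplicative translate $\mathrm{Hyp}$ of the irreducible hypergeometric object whose parameters are the roots of $q_0,q_\infty$ of order prime to the characteristic.

By [Ka, 8.4.2], $\mathrm{Hyp}$ has Euler characteristic $1$ and the tame local monodromy described in (a), with block sizes equal to the multiplicities. If the characteristic divides no $\gamma_j$, it is tame of rank $n$ with exactly one singularity in $\mathbb G_m$, where the monodromy is a pseudoreflection.

The complex $\mathcal K$ is the compactly supported direct image of $\mathcal L_\psi(\sum y_j)[\kappa+3]$ under $y\mapsto\prod y_j^{\gamma_j}$. Integrate first along the orbits of scaling. Generically on $\mathbb G_m$, this gives an exact sequence
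$$H_c^{\kappa+1}(\mathbb G_m^{\kappa+1})\to\mathcal H^{-1}(\mathcal K)\to R^\kappa\phi_!\bar{\mathbb Q}_\ell(-1)\to H_c^{\kappa+2}(\mathbb G_m^{\kappa+1})\to0,$$
and shows that the other $R^i\phi_!$ are geometrically constant. The image of the middle arrow is the primitive part.

By Künneth, $R\Gamma_c(\mathbb G_m,\mathcal K\otimes\mathcal L_\xi)$ is concentrated in degree $0$ for every Kummer sheaf $\mathcal L_\xi$. So $\mathcal K$ has no Kummer quotient. Its top weight quotient is geometrically semisimple, so all its Kummer constituents have lower weight. The image of $R^\kappa\phi_!\to R^\kappa\phi_*$ is pure of weight $\kappa$, and the nonprimitive quotient of $R^\kappa\phi_!$ has weight $0$. Hence $\mathcal H_F$ has no Kummer constituent.

If every $\xi^{\gamma_j}$ is nontrivial, then $\phi^*\mathcal L_\xi$ has nontrivial tame monodromy along each boundary hyperplane. So $R\Gamma_c(\Pi,\phi^*\mathcal L_\xi)=R\Gamma(\Pi,\phi^*\mathcal L_\xi)$. Thus, for all but finitely many $\xi$, the cone of $R\phi_!\to R\phi_*$ has no cohomology on $\mathbb G_m$ after twisting by $\mathcal L_\xi$.

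For general $\xi$, each twisted perverse constituent of this cone has cohomology only in degree $0$. These constituents therefore have Euler characteristic $0$, and $\mathrm{Hyp}$ is not among them. So generically $\mathcal H_F[1]=\mathrm{Hyp}$, and $\mathcal H_F$ is the weight $\kappa$ quotient of the primitive part. This proves (a).

Parts (b) and (c) follow by specializing to a large prime. By §5.1 the sheaves are lisse over a localization of $\mathbb Z$. They are tame along $0,M,\infty$ by Abhyankar's lemma, so specialization preserves geometric and local monodromy. ∎

## 6. Proof of Theorem B

Write $M=M_+/M_-$, with $M_+=\prod_{\gamma_j>0}\gamma_j^{\gamma_j}$. Let $c$ be the sum of $w(\lambda)$ over the roots cancelled in (1). A telescoping sum gives $\sum_{\lambda^d=1}w(\lambda)=d\,v(d)$. Hence
$$v(M_+)=s_0+c,\qquad v(M_-)=s_\infty+c.$$

Put $u=Mt=\eta_0\pi^m$, with $\eta_0$ a unit. Then $m=k+s_0-s_\infty$. Every term of $v(M)=\sum\gamma_jv(\gamma_j)$ is divisible by $p$, so $m\equiv k\pmod p$. We use the family $f:\mathcal X\to B$ of §5.1 for this $m$, over $\mathcal O$, at the point $(\pi,\eta_0)$.

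### 6.1. The upper bound

Regard the sheaves $R^i\phi_!\mathbb Q_\ell$ as sheaves on the $t$-line minus $\{0,1\}$ over $K$. Let $\mathcal V$ be an irreducible constituent of one of them, with functions $\chi,\delta$ as in §3.

The map $(\tau,\eta)\mapsto\eta\tau^m/M$ makes $U$ a trivial $\mathbb G_m$-bundle over this curve, so $\mathcal V$ remains irreducible on $U$. By the spectral sequence of the boundary stratification, it is a subquotient of the relative cohomology of a closed stratum of $(\mathcal X,\partial)$. Each stratum is smooth over $\mathcal O$ and projective over $B$. So Proposition 2 applies.

For $x\geq0$, put $\mu(x)=x$ if $p\nmid k$, and $\mu(x)=\min(px,x+1)$ if $p\mid k$. For $x>0$, on the polydisc $B_{x+1}$ we have $v(\tau/\pi-1)\ge x$ and $v(\eta/\eta_0-1)\ge x+1$. By the binomial theorem, $B_{x+1}$ maps into $D(t,k+\mu(x))$. Pull back sections and apply Propositions 2 and 3(c). For the breaks $b_i$ of $\mathcal V_t$ this gives
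$$\#\{i:b_i>x\}\le\operatorname{rank}\mathcal V-\chi(t,k+\mu(x)).$$
Integrate with respect to $\mu(x)$ and use (5). Since $D(t,k)=D(0,k)$ and $\max(0,v(t-1)-k)=\max(0,v(t-1))$, we obtain
$$\sum_i\mu(b_i)\le\delta(0,k)+a_1\max(0,v(t-1)).\tag{7}$$

It remains to compute $\delta(0,k)$. By Proposition 3(a), the function
$$h(r)=\delta(0,r)-a_1\min(0,r)$$
has left derivative $\chi(0,r)-\operatorname{rank}\mathcal V+a_0$. By Proposition 3(c), *$h$ is convex with integer slopes.*

Take $\mathcal V=\mathcal H_{\mathbb Q}$. By Lemma 4(b) and Proposition 3(b), $h(r)=s_\infty-r$ for $r\ll0$ and $h(r)=s_0$ for $r\gg0$. Its only possible slopes are therefore $-1$ and $0$. This forces $h(r)=\max(s_0,s_\infty-r)$, that is,
$$\delta(0,k)=R(k).$$
Now (7) proves part (2). It also gives $\operatorname{Sw}(H_t)\le R(k)$ in part (1).

For every other constituent, $a_1=0$ and $h$ is constant near both ends, hence constant. By (7) and Lemma 4(c), the other constituents of $H^\kappa_c(X_u)$ have total Swan conductor at most $c$. Likewise $\operatorname{Sw}H_c^i(X_u)=0$ for $i\ne\kappa$.

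### 6.2. Equality when $p\nmid k$

Now $m$ is a unit in $\mathcal O$. By (6), $d\log\eta$ vanishes nowhere, even in characteristic $p$. Since $\eta$ is a unit, it follows that $\eta$ is smooth on every stratum. So $\mathcal A=\{\eta=\eta_0\}$ is smooth over $\mathcal O$ with relative snc boundary, and
$$\Omega^1_{\mathcal A}(\log\partial)\cong\operatorname{pr}^*\mathcal E,\qquad d\log\tau\mapsto m^{-1}\operatorname{pr}^*\omega .$$

Let $\mathcal Z=\{\tau=\pi\}\subset\mathcal A$. Locally its equation is $\pi=\text{unit}\cdot\prod x_i^{e_i}$, in coordinates adapted to the boundary. Thus $\mathcal Z$ is regular, flat and projective over $\mathcal O$, and $\partial$ cuts out an snc divisor with complement $X_u$. Its sheaf of relative logarithmic differentials is the cokernel of the section $\operatorname{pr}^*\omega$ of $\operatorname{pr}^*\mathcal E|_{\mathcal Z}$.

For such a model, the logarithmic conductor formula of Kato and Saito ([KS1, Thm. 6.2.5], [KS2, (0.7)]) states that
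$$\sum_i(-1)^{i+\kappa}\operatorname{Sw}H^i_c(X_u)$$
is the degree of the localized Chern class $c_{\kappa+1}$ of this sheaf. For the cokernel of a section of a bundle of rank $\kappa+1$, that class is the localized top Chern class of the section.

(The proper case [KS1] suffices here. Adding a horizontal boundary component $\{x=0\}$ multiplies one local coordinate of $d\log\tau$ by $x$. This adds to the degree the corresponding degree for that component, in agreement with excision for $H_c^*$.)

The map $\operatorname{pr}$ sends $\mathcal Z$ birationally onto the hypersurface
$$A\prod_{\gamma_j>0}y_j^{\gamma_j}=A'\prod_{\gamma_j<0}y_j^{-\gamma_j}$$
in $\mathbf P_{\mathcal O}$, where $u=A'/A$ and $\min(v(A),v(A'))=0$. The section $\omega$ is regular, with zero scheme $[\gamma]$. By the projection formula, the degree is the intersection number of this hypersurface with $[\gamma]$. Since $k\ne0$,
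$$\operatorname{Sw}H_c^\kappa(X_u)=v(AM_+-A'M_-)=v\big(AM_+(1-t)\big)=\max(0,-m)+s_0+c+\min(0,k).$$
The right side is $R(k)+c$. By §6.1, $H_t$ contributes at most $R(k)$ and the other constituents contribute at most $c$. Therefore $\operatorname{Sw}(H_t)=R(k)$.

### 6.3. The tame part when $p\nmid k$

We compare $\mathcal Z$ with its equal characteristic analogue
$$\mathcal Z'=\mathcal A_{\mathbb F}\times_{\mathbb F[\tau]}\mathbb F[[\tau]].$$
The complement of the boundary in $\mathcal Z'$ is $X_{u'}$ over $K'=\mathbb F((\tau))$, where $u'=\bar\eta_0\tau^m$. The schemes $\mathcal Z$ and $\mathcal Z'$ have the same closed fibre $\{\tau=\pi=0\}$. Along it, the local equations of $\partial$ are part of a regular system of parameters on each of $\mathcal A$, $\mathcal Z$ and $\mathcal Z'$.

For $e$ prime to $p$, let $\mathcal M_e$ be the direct image of $\Lambda$ from the cover of $\{\tau\ne0\}$ given by $\tau^{1/e}$. Let $j$ be the inclusion of the complement of $\partial$. By Gabber's absolute purity [Fu], the stalks of $Rj_*\mathcal M_e$ are the cohomology of the local tame fundamental group. This group is the same for the three schemes. So, along the closed fibre, $Rj_*\mathcal M_e$ commutes with restriction from $\mathcal A$ to $\mathcal Z$ and to $\mathcal Z'$.

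The same holds if we first extend by zero across the horizontal boundary: resolve that extension by the restrictions of $\mathcal M_e$ to the closed horizontal strata.

Proper base change now identifies the absolute cohomology of $X_u$ over $K(\pi^{1/e})$ with that of $X_{u'}$ over $K'(\tau^{1/e})$, with and without compact supports. The identifications respect the action of $\mu_e$ and the map forgetting supports.

Pass to the limit over $e$, and then over $\Lambda$. We obtain an identification of the wild inertia invariants in geometric cohomology. Taking these invariants is exact, so it commutes with taking the image of $H_c^\kappa\to H^\kappa$. Hence
$$H_t^{\,\text{wild inertia}}\cong(\mathcal H_{\mathbb F_p})_{u'}^{\,\text{wild inertia}}$$
as representations of tame inertia.

The map $\tau\mapsto u'$ is tamely ramified of degree $|m|$, over $0$ if $m>0$ and over $\infty$ if $m<0$. By Lemma 4(a), a generator of tame inertia acts on the right side as the $|m|$-th power of a matrix with one Jordan block for each distinct root of $q$ of order prime to $p$. A block with eigenvalue $\lambda$ contributes one dimension of invariants if $\lambda^m=1$, and none otherwise. Any $\lambda$ with $\lambda^m=1$ has order prime to $p$. Thus
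$$\dim H_t^G=\#\{\lambda:q(\lambda)=0,\ \lambda^m=1\}.$$
Together with §6.2, this proves part (1). ∎
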